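\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{S}^{1}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}(2,\R)}
\newcommand{\Aff}{\mathrm{Aff}_{+}(\R)}
\newcommand{\PSLt}{\widetilde{\mathrm{PSL}}(2,\R)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}

\title{Classification of closed transitive circle groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a closed subgroup of $\Homeo_+(\T)$ with no countable orbit. We prove that $G$ is conjugate to $\SO$, to $\PSL_k(2,\R)$ or to $\Homeo_k(\T)$. In particular, the list of closed transitive circle groups proposed by Ghys is complete. Giblin and Markovic had established this for groups containing a non-constant path. We also obtain the corresponding list for the real line, and prove that an arbitrary closed subgroup of $\Homeo_+(\T)$ either contains a non-trivial one-parameter subgroup or has arbitrarily small open subgroups.
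\end{abstract}

\maketitle

\section{Introduction}

We write $\Homeo_+(\T)$ and $\Homeo_+(\R)$ for the groups of orientation preserving homeomorphisms of the circle and the line, with the compact-open topology. For $k\geq1$, the group $\Homeo_k(\T)$ consists of all lifts of elements of $\Homeo_+(\T)$ to the $k$--fold cover of the circle, and $\PSL_k(2,\R)$ consists of all lifts of M\"obius transformations. Lifting to the universal cover instead gives the subgroups $\Homeo_{\Z}(\R)$ and $\PSLt$ of $\Homeo_+(\R)$. Finite sets count as countable, and one-parameter subgroups are continuous.

Our main result is the following.

\begin{thm}\label{thm:circle}
Let $G$ be a closed subgroup of $\Homeo_+(\T)$ which is transitive or, more generally, has no countable orbit. Then $G$ is conjugate in $\Homeo_+(\T)$ to one of:
\begin{enumerate}
\item the rotation group $\SO$;
\item $\PSL_k(2,\R)$, for some $k\geq1$;
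\item $\Homeo_k(\T)$, for some $k\geq1$.
\end{enumerate}
\end{thm}

Ghys \cite{GH} asked whether every closed transitive subgroup appears in this list. Giblin and Markovic \cite{GM} proved that it does if it contains a non-constant continuous path; see also the account in \cite{LR}. Bonatti, Carnevale and Triestino \cite{BCT} later produced such a path in the closure of any non-elementary, non-locally discrete group whose non-trivial elements have a uniformly bounded number of fixed points. Theorem \ref{thm:circle} answers Ghys's question in full. Its hypothesis on orbits is necessary as well as sufficient, and cocompact Fuchsian groups show that density of all orbits would not be enough.

We deduce Theorem \ref{thm:circle} from a classification on the line.

\begin{thm}\label{thm:line}
Let $G$ be a closed subgroup of $\Homeo_+(\R)$ with no countable orbit. Then $G$ is conjugate in $\Homeo_+(\R)$ to one of:
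\begin{enumerate}
\item $\{x\mapsto ax+b: a\in\Delta,\ b\in\R\}$, for a closed subgroup $\Delta$ of $\R_{>0}$;
\item $\PSLt$;
\item $\Homeo_{\Z}(\R)$;
\item $\Homeo_+(\R)$.
\end{enumerate}
\end{thm}

The proof studies locally compact sets of $n$--tuples which are locally preserved by the elements of $G$ near the identity. If all such sets are open, then $G$ is dense. Otherwise we take the least $n$ for which one of them is not open, and call it the rank. The central step, Theorem \ref{thm:sheet}, shows that in this least dimension the set can be replaced by the graph of a continuous function which is strictly monotone in each variable. Rank one corresponds to a point with open stabiliser. In rank two the graph extends to a homeomorphism commuting with an open subgroup, and we pass to a quotient. In higher rank the graph forces equicontinuity, and we obtain a Lie group.

The same method applies with no assumption on the orbits. It determines exactly which closed groups satisfy the path hypothesis of \cite{GM}.

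\begin{thm}\label{thm:general}
Let $G$ be any closed subgroup of $\Homeo_+(\T)$. A point is moved by some one-parameter subgroup of $G$ if and only if it lies outside the closure of the union of the countable orbits. Moreover, the following are equivalent:
\begin{enumerate}
\item $G$ contains no non-constant continuous path;
\item the points with countable orbit are dense in $\T$;
\item every neighbourhood of the identity in $G$ contains an open subgroup;
\item $G$ is totally disconnected.
\end{enumerate}
\end{thm}

The next statement was proved in \cite{GM} for continuously $n$--transitive groups, in connection with Bestvina's problem list \cite{BE}.

\begin{thm}\label{thm:four}
A subgroup of $\Homeo_+(\T)$ which acts transitively on the $n$--element subsets of $\T$, for some $n\geq4$, is dense.
\end{thm}

We use neither the classification in \cite{GM} nor the convergence group theorem, although the passage to a quotient by a commuting homeomorphism has a counterpart in \cite[Section 3]{GM}. Two other devices have familiar sources. Testing a closed invariant set at the points where a ball touches it goes back to Bony's work on vector fields \cite{BO}. Showing that an automorphism group is a Lie group by first proving it locally compact is a standard strategy in topological geometry; see for example \cite{CHS}.

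Sections 2 and 3 introduce the rank and construct the monotone graph. Sections 4 and 5 treat actions of finite rank, and Section 6 those of infinite rank. The four theorems above are proved in Section 7.

\section{Local Invariance}

In Sections 2--5, $M$ is a finite disjoint union of oriented lines and circles, and $G$ is a topological group acting continuously on $M$, preserving each component and its orientation. The action need not be faithful, and the topology of $G$ may be finer than the compact-open topology. A statement holds \emph{for small $g$} if it holds for all $g$ in some neighbourhood of the identity of $G$.

Let $P_n=P_n(M)\subset M^n$ be the space of $n$--tuples of distinct points, with the diagonal action of $G$.

\begin{defn}
A set $K\subset P_n$ is \emph{locally invariant} if it is locally compact and, for each compact $C\subset K$, we have $gC\subset K$ for small $g$.
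\end{defn}

Open sets are locally invariant, and so are closed sets invariant under an open subgroup. Local invariance is preserved by finite intersections and by taking preimages under coordinate projections. In particular it passes to relatively open subsets.

\begin{defn}
The \emph{rank} of the action is the least $d\geq1$ such that $P_d$ contains a locally invariant set which is not open. If there is no such $d$, the rank is infinite.
\end{defn}

The rank is unchanged on passing to an open subgroup. We will exploit its minimality through the following lemma.

\begin{lem}\label{lem:proj}
Let $K\subset P_m$ be locally invariant and let $\pi\colon P_m\to P_n$ be a coordinate projection, where $n\geq 1$ is less than the rank. If $K\cap\pi^{-1}(y)$ is compact and non-empty, then $\pi(K)$ is a neighbourhood of $y$.
\end{lem}

\begin{proof}
Choose a relatively open set $N\subset K$ which contains $K\cap\pi^{-1}(y)$ and has compact closure $\overline N$ in $K$. The compact set $E=\pi(\overline N\setminus N)$ does not contain $y$. Thus $K'=\pi(\overline N)\setminus E$ is locally compact and contains $y$.

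If $C\subset K'$ is compact, then $\overline N\cap\pi^{-1}(C)$ is a compact subset of $N$ which projects onto $C$. Small elements $g$ carry it into $N$ and satisfy $gC\cap E=\emptyset$, so $gC\subset K'$. Hence $K'$ is locally invariant. It is open because $n$ is less than the rank.
\end{proof}

\section{The set $\Gamma$}

Throughout this section the rank $d$ is finite. A \emph{box} in $P_d$ is a product of pairwise disjoint open intervals of $M$. We identify each factor with an interval of $\R$, using either orientation. Whatever orientations are chosen, small elements of $G$ act on a compact part of the box by an increasing map in each coordinate.

Write $x\leq y$ if $x_i\leq y_i$ for all $i$, and $x\ll y$ if $x_i<y_i$ for all $i$. The standard basis vectors are denoted by $e_i$. A subset $A$ of a box $B$ is a \emph{lower set} if $y\in A$, $x\in B$ and $x\leq y$ imply $x\in A$.

\begin{lem}\label{lem:lower}
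There are a box $B\subset P_d$ and a locally invariant lower set $A$, closed in $B$, with $\emptyset\neq A\neq B$.
\end{lem}

\begin{proof}
Take a locally invariant set $K\subset P_d$ which is not open. We may assume that it is a closed subset of a box. A \emph{corner} of $K$ is a pair $(p,\sigma)$, with $p\in K$ and $0\neq\sigma\in\{-1,0,1\}^d$, such that $p$ is isolated in
$$
K\cap\Big\{p+\sum_i t_i\sigma_ie_i: t_i\geq0\Big\}.
$$
Corners exist. Indeed, take $c\notin K$ close to a boundary point of $K$, let $p$ be a point of $K$ nearest to $c$ in the Euclidean norm, and put $\sigma_i=\operatorname{sign}(c_i-p_i)$.

Choose a corner for which $S=\{i:\sigma_i\neq0\}$ has as many elements as possible. After translating and reversing coordinates, $p=0$ and $\sigma_i=1$ for $i\in S$. Write points as $(u,w)$, where $u\in\R^S$ and $w$ consists of the remaining coordinates, if any. Choose a cube $Q=[-r,r]^d$ in the box such that the origin is the only point $(u,0)\in K\cap Q$ with $u\geq0$. By compactness there is $\delta\in(0,r/8)$ such that
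\begin{equation}\label{eq:inside}
(u,w)\in K\cap Q,\quad \min_i u_i\geq-2\delta,\quad |w|\leq4\delta
\quad\Longrightarrow\quad (u,w)\in(-r/2,r/2)^d.
\end{equation}
Put $B=(-\delta,\delta)^S$, and for $|w|<\delta$ put
$$
A_w=\{v\in B: (u,w)\in K\cap Q\text{ for some }u\geq v\}.
$$
This is a lower set, closed in $B$.

We claim that $A_w$ does not depend on $w$. Let $|w|,|w_0|<\delta$ and $v\in A_{w_0}$. For each positive integer $N$, let $(u^N,w^N)$ minimise
$$
\Phi_N(u',w')=\frac1N\sum_{i\in S}e^{N(v_i-u'_i)}+|w'-w|^2
$$
on $K\cap Q$. Since $v\in A_{w_0}$, the minimum is at most $d/N+4\delta^2$. Hence, as $N\to\infty$,
$$
u^N_i\geq v_i-o(1),\qquad |w^N-w|\leq2\delta+o(1).
$$
By \eqref{eq:inside}, the minimiser is interior to $Q$ for large $N$. The function $\Phi_N$ strictly decreases when a coordinate $u'_i$ increases or a coordinate $w'_j$ moves towards $w_j$. So the minimiser is a corner, with signs $1$ on $S$ and $\operatorname{sign}(w_j-w^N_j)$ off $S$. The choice of $S$ forces $w^N=w$. Passing to a convergent subsequence gives $v\in A_w$, as claimed.

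Set $A=A_0$. It contains the origin and no other point $v\geq0$, so it is not open. Let $C\subset A$ be compact. For $v\in C$ choose $(u,0)\in K\cap Q$ with $u\geq v$. By \eqref{eq:inside} and the local invariance of $K$, the following hold for small $g$, uniformly in $v$: the point $g(u,0)=(gu,w)$ lies in $K\cap Q$, we have $|w|<\delta$, and $gv$ lies in $B$ and satisfies $gv\leq gu$. Thus $gv\in A_w=A$.

So $A$ is a locally invariant subset of $P_{|S|}$ which is not open. The definition of the rank now gives $|S|=d$.
\end{proof}

Fix such a set $A$, and let $\Gamma$ be its boundary in $B$. This is non-empty because $B$ is connected. The following properties are immediate from the definition of a lower set.
\begin{enumerate}
\item[(a)] If $y\in A$, $x\in B$ and $x\ll y$, then $x\in\Int A$. In particular $\Int A$ is dense in $A$.
\item[(b)] $\Int A$ is a lower set. Hence, if $x\leq y\leq z$ and $x,z\in\Gamma$, then $y\in\Gamma$.
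\end{enumerate}

The set $\Gamma$ is locally invariant. To see this, let $C\subset\Gamma$ be compact and let $N$ be a compact neighbourhood of $C$ in $B$. For small $g$ we have $gC\subset A\cap\Int N$ and $g^{-1}(A\cap N)\subset A$. If $gx$ were interior to $A$ for some $x\in C$, then $x$ would be too.

\begin{cor}\label{cor:one}
The rank is one if and only if some point of $M$ has open stabiliser.
\end{cor}

\begin{proof}
A single point is locally invariant exactly when its stabiliser is open. When $d=1$, the set $\Gamma$ is a single point.
\end{proof}

Now assume that $d\geq2$. By a \emph{segment} we mean a non-degenerate closed line segment parallel to a coordinate axis. Our aim is to find an open part of $\Gamma$ containing no segment.

\begin{lem}\label{lem:cyl}
There is no box $B'\subset B$ meeting $\Gamma$ in which membership of $A$ is independent of one of the coordinates.
\end{lem}

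\begin{proof}
Otherwise, after permuting coordinates, $B'=B''\times I$ and $A\cap B'=A''\times I$. The set $A''\subset P_{d-1}$ is locally invariant. It is a non-empty proper closed subset of $B''$, so it is not open. This contradicts the definition of $d$.
\end{proof}

\begin{lem}\label{lem:generic}
Some point of $\Gamma$ lies on no segment contained in $\Gamma$.
\end{lem}

\begin{proof}
Suppose not. By Baire's theorem there are $i$, a sign $\epsilon$, a number $\eta>0$ and a box $B'\subset B$ meeting $\Gamma$ such that
$$
x+[0,\eta]\epsilon e_i\subset\Gamma\qquad\text{for all }x\in\Gamma\cap B'.
$$
We may take the sides of $B'$ shorter than $\eta$. Consider points $x$ and $x'=x+te_i$ of $B'$, with $t>0$.

Suppose $\epsilon=1$. If $x\in A$ and $x'\notin A$, then $[x,x']$ meets $\Gamma$, so $x'\in\Gamma\subset A$, which is absurd. Thus membership of $A$ in $B'$ is independent of the $i$--th coordinate. Suppose $\epsilon=-1$. If $x\in\Int A$ and $x'\notin\Int A$, then $[x,x']$ meets $\Gamma$, so $x\in\Gamma$, which is again absurd. Thus membership of $\Int A$ is independent of the $i$--th coordinate, and by (a) so is membership of $A$. Both cases contradict Lemma \ref{lem:cyl}.
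\end{proof}

We place the origin at a point given by Lemma \ref{lem:generic}.

\begin{prop}\label{prop:strict}
For some $\delta>0$, the set $\Gamma\cap(-\delta,\delta)^d$ contains no segment.
\end{prop}

\begin{proof}
Fix a cube $Q=[-r,r]^d\subset B$. By (b), the coordinate axes meet $\Gamma$ only at the origin. By compactness, if $d-1$ coordinates of a point of $\Gamma\cap Q$ tend to zero, then so does the remaining one. Write points as $(y,z,h)\in\R^{d-2}\times\R\times\R$. Applying the last observation twice, we find $\delta\in(0,r)$ such that
\begin{equation}\label{eq:trap}
(y,z,a),(y,z,b)\in\Gamma\cap Q,\quad (y,a)\in[-\delta,\delta]^{d-1}
\quad\Longrightarrow\quad |z|<r,\ |b|<r.
\end{equation}
We choose $\delta$ so that this holds for every ordering of the coordinates.

Suppose that $\Gamma\cap(-\delta,\delta)^d$ contains a segment. We may assume that its last coordinate runs from $a$ to $b>a$. Then
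$$
Y=\{y\in(-\delta,\delta)^{d-2}:(y,z,a),(y,z,b)\in\Gamma\text{ for some }z\in[-r,r]\}
$$
is non-empty and closed in $(-\delta,\delta)^{d-2}$. We first show that $Y$ has non-empty interior. For $d=2$ there is nothing to prove, so let $d\geq3$.

We claim that for each $y\in Y$ and each $i\leq d-2$, the set $Y$ contains a segment parallel to $e_i$ with endpoint $y$. If not, there are $s<y_i<t$ in $(-\delta,\delta)$ such that replacing $y_i$ by either $s$ or $t$ gives a point outside $Y$. Consider the locally invariant set
$$
K=\{(y',z',a',b'): (y',z',a'),(y',z',b')\in\Gamma\cap\Int Q,\ \ a'<b',\ \ s<y'_i<t\}\subset P_{d+1}.
$$
Let $C\subset K$ be defined by the further conditions
$$
y'_j=y_j\ \ (j\neq i),\qquad a'=a,\qquad b'\geq b.
$$
It is non-empty, by \eqref{eq:trap} and because $y\in Y$. It is also compact. Indeed, at a point of its closure we have $|z'|,|b'|<r$ by \eqref{eq:trap}. We also have $(y',z',b)\in\Gamma$ by (b), so that $y'\in Y$ and $y'_i\neq s,t$.

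Let $b^*$ be the maximum of $b'$ on $C$, and let $\pi\colon P_{d+1}\to P_{d-1}$ forget $y'_i$ and $z'$. The fibre of $K$ over $((y_j)_{j\neq i},a,b^*)$ is compact and non-empty. By Lemma \ref{lem:proj}, $\pi(K)$ contains a point $((y_j)_{j\neq i},a,b')$ with $b'>b^*$. This contradiction proves the claim.

By Baire's theorem there are $\eta>0$, signs $\epsilon_1,\dots,\epsilon_{d-2}$ and a non-empty relatively open set $O\subset Y$ such that $y+[0,\eta]\epsilon_ie_i\subset Y$ for all $y\in O$ and all $i$. Starting at a point of $O$ and making sufficiently short moves in these $d-2$ directions in turn, we remain in $O$. Hence $Y$ contains an open box $Y'$.

We return to general $d\geq2$, ignoring the variable $y$ if $d=2$. The box $B'=Y'\times(-r,r)\times(a,b)$ meets $\Gamma$, by \eqref{eq:trap} and (b). Let $(y,z,h)\in A\cap B'$. Take $y'\ll y$ in $Y'$, and take $z'$ with $(y',z',a),(y',z',b)\in\Gamma$. If $z'<z$, then (a) would put $(y',z',a)$ in $\Int A$. So $z\leq z'$, and therefore $(y',z,b)\in A$. Letting $y'\to y$ gives $(y,z,b)\in A$. Thus membership of $A$ in $B'$ is independent of $h$, contrary to Lemma \ref{lem:cyl}.
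\end{proof}

\begin{defn}
A \emph{sheet} is a non-empty locally invariant subset of $P_d$ which, near each of its points, is the graph $x_d=F(x_1,\dots,x_{d-1})$ of a continuous function, defined on a box and strictly monotone in each variable.
\end{defn}

\begin{thm}\label{thm:sheet}
Every action of finite rank $d\geq2$ has a sheet.
\end{thm}

\begin{proof}
By Proposition \ref{prop:strict} and (b), distinct points of $\Gamma\cap(-\delta,\delta)^d$ are incomparable. In particular $\frac\delta2e_d\notin A$ and $-\frac\delta2e_d\in\Int A$. So for each $x$ in a small box about $0\in\R^{d-1}$, there is exactly one $F(x)\in(-\delta,\delta)$ with $(x,F(x))\in\Gamma$, and $|F(x)|<\delta/2$. The function $F$ is continuous because $\Gamma$ is closed in $B$. It is strictly decreasing in each variable by incomparability. Its graph is open in $\Gamma$, hence locally invariant.
\end{proof}

\section{Implications of finite rank}

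Assume that $2\leq d<\infty$. We now continue a sheet to a global object. Let $\pi_i\colon M^d\to M$ be the $i$--th coordinate, and let $\rho_i\colon M^d\to M^{d-1}$ forget it. On a sheet each $\rho_i$ is locally injective, by strict monotonicity, and hence a local homeomorphism.

\begin{lem}
The intersection of two sheets is open in each of them.
\end{lem}

\begin{proof}
Let $q$ lie on the sheets $\Gamma_1$ and $\Gamma_2$. Shrink them around $q$ so that $\rho_d$ is injective on each. By Lemma \ref{lem:proj}, $\rho_d(\Gamma_1\cap\Gamma_2)$ is a neighbourhood of $\rho_d(q)$. By injectivity, $\Gamma_1\cap\Gamma_2$ is a neighbourhood of $q$ in each sheet.
\end{proof}

The union of all sheets therefore has a topology in which every sheet, with its usual topology, is an open subspace. This space is locally Euclidean of dimension $d-1$. It is Hausdorff, since it injects continuously into $P_d$. We call its components \emph{leaves}. A leaf is second countable by the Poincar\'e--Volterra theorem, because $\rho_d$ is a local homeomorphism from it to $M^{d-1}$. Since conjugation in $G$ is continuous, $G$ permutes the sheets and hence the leaves.

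\begin{prop}\label{prop:leaf}
The stabiliser $H$ of a leaf $L$ is open in $G$ and acts continuously on $L$. Each $\pi_i(L)$ is a component $M_i$ of $M$, and $\pi_i\colon L\to M_i$ has a continuous local section through every point of $L$.
\end{prop}

\begin{proof}
The first assertion follows by applying local invariance to a compact neighbourhood of a point in a sheet. Local sections exist because $\pi_i$ factors through $\rho_j$ for $j\neq i$. Thus $\pi_i(L)$ is open, connected and $H$--invariant. Any boundary point of it would be fixed by $H$, contrary to Corollary \ref{cor:one}.
\end{proof}

\begin{cor}\label{cor:two}
Suppose that $d=2$ and that $M$ is a union of lines. Then each leaf is the graph of a homeomorphism $M_1\to M_2$ which commutes with an open subgroup of $G$.
\end{cor}

\begin{proof}
The maps $\pi_1$ and $\pi_2$ are local homeomorphisms from a connected one-manifold onto lines. So they are homeomorphisms, and $\pi_2\pi_1^{-1}$ commutes with $H$.
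\end{proof}

\section{Lie Groups}

We recall two classical theorems. For the first see \cite{TA}, and for the second see \cite[Section 4.1]{GH}. We write $\Aff$ for the group of increasing affine maps.

\begin{thm}[Gleason--Yamabe]\label{thm:GY}
A locally compact Hausdorff group is a Lie group if some neighbourhood of the identity contains no non-trivial subgroup.
\end{thm}

\begin{thm}[Lie]\label{thm:Lie}
If a connected Lie group acts continuously and transitively on $\R$, then its image in $\Homeo_+(\R)$ is conjugate to the translation group, to $\Aff$ or to $\PSLt$. For a transitive action on $\T$, the image is conjugate to $\SO$ or to some $\PSL_k(2,\R)$.
\end{thm}

These groups are closed, and their Lie topologies agree with the compact-open topology.

\begin{lem}\label{lem:norm}
Among orientation preserving homeomorphisms, the normaliser of the translation group is $\Aff$. Each of the other groups in Theorem \ref{thm:Lie} is its own normaliser.
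\end{lem}

\begin{proof}
If $f$ normalises the translations, then $f(x+t)=f(x)+\alpha(t)$ with $\alpha$ continuous and additive, so $f$ is affine. This also settles $\Aff$, whose commutator subgroup is the translation group, and $\SO$, by lifting to $\R$.

In $\PSLt$, the one-parameter subgroups which contain the centre are the conjugates of the translation group. So a normalising map, after composition with an element of $\PSLt$, normalises the translations and is affine. It commutes with the positive generator of the centre, so it is a translation. The case of $\PSL_k(2,\R)$ follows by lifting.
\end{proof}

For the rest of this section $3\leq d<\infty$, and $L$ is a leaf with stabiliser $H$. The group $\Homeo(L)$ is a Polish group in the compact-open topology. Let $\cA$ consist of those $h\in\Homeo(L)$ for which there are $h^{(i)}\in\Homeo_+(M_i)$ with
$$
\pi_i\circ h=h^{(i)}\circ\pi_i\qquad(1\leq i\leq d).
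$$
The local sections of $\pi_i$ show that the homomorphisms $h\mapsto h^{(i)}$ are continuous and that $\cA$ is closed in $\Homeo(L)$. An element $h$ is determined by the $h^{(i)}$. The action of $H$ gives a continuous homomorphism $H\to\cA$.

\begin{lem}\label{lem:spread}
If a sequence $h_n\in\cA$ converges to the identity uniformly on a non-empty open subset of $L$, then it converges to the identity in $\cA$.
\end{lem}

\begin{proof}
Let $L'\subset L$ be the open set of points near which $h_n\to\id$ uniformly. Let $E_i\subset M_i$ be the corresponding open set for $h_n^{(i)}$. Then $\pi_i(L')\subset E_i$. We first prove:
\begin{enumerate}
\item[$(*)$] If $q\in\overline{L'}$ and, for some $i$, we have $\pi_j(q)\in E_j$ for all $j\neq i$, then $q\in L'$.
\end{enumerate}
Choose an open neighbourhood $N$ of $q$ which $\rho_i$ maps homeomorphically onto an open subset of $\prod_{j\neq i}E_j$, and let $s$ be the inverse map. Let $N'$ be a connected open neighbourhood of $q$ with compact closure in $N$. For large $n$ the map $s\rho_ih_n$ is defined on $N'$, and these maps converge uniformly to the identity there. For large $n$ it agrees with $h_n$ at a chosen point of $L'\cap N'$. Both maps are lifts of $\rho_ih_n$ through the local homeomorphism $\rho_i$, and $L$ is Hausdorff, so they agree on $N'$. This proves $(*)$.

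Since $L$ is connected, it now suffices to show that if $L'$ meets a chart of the form $x_d=F(x_1,\dots,x_{d-1})$ over a box, then it contains the chart. We label points of the chart by their first $d-1$ coordinates. Any two are joined by a finite chain of segments. So, after renumbering these coordinates, it suffices to prove the following: if $(t,y,w)\in L'$ for all $t$ in an open interval with endpoint $t_0$, and $(t_0,y,w)$ lies in the chart, then $(t_0,y,w)\in L'$. Here $y\in\R$ and $w\in\R^{d-3}$.

The point $y$ and the entries of $w$ lie in the corresponding sets $E_j$. Let $J\subset E_2$ be a small open interval about $y$. By $(*)$ with $i=d$ and the connectedness of $J$, we have $\{t\}\times J\times\{w\}\subset L'$ for each $t$ in our interval. Hence $F(t,J,w)\subset E_d$. Since $F$ is continuous and strictly monotone in its second variable, $F(t,J,w)$ contains $F(t_0,y,w)$ when $t$ is close to $t_0$. Now $(*)$ with $i=1$ gives $(t_0,y,w)\in L'$.
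\end{proof}

\begin{prop}\label{prop:Lie}
$\cA$ is a Lie group.
\end{prop}

\begin{proof}
Choose a chart of $L$ which is the graph of $F$ over a box containing $[-3,3]^{d-1}$, and again label its points by their first $d-1$ coordinates. Let $\ell>0$ be the minimum of $|F(x)-F(x')|$ over all $x,x'\in[-2,2]^{d-1}$ with $x'-x=4e_i$ for some $i$.

Let $V$ consist of those $h\in\cA$ such that both $h$ and $h^{-1}$ map $[-2,2]^{d-1}$ into the chart and change each of the $d$ coordinates of its points by less than $\min(1/2,\ell/3)$. This is a symmetric neighbourhood of the identity. For $h\in V$ and $x\in[-2,2]^{d-1}$ we have
\begin{equation}\label{eq:equiv}
h^{(d)}F(x)=F(h^{(1)}x_1,\dots,h^{(d-1)}x_{d-1}).
\end{equation}

We claim that the maps $h^{(1)}$, for $h\in V$, are equicontinuous on $[-1,1]$. Otherwise, passing to a subsequence and to inverses, we find $h_n\in V$ and a fixed non-degenerate interval $[a,b]\subset[-2,2]$ such that the length of $h_n^{(1)}[a,b]$ tends to zero. For $y\in[-2,2]$ put $I_y=F([a,b],y,0)$, where $0\in\R^{d-3}$. By \eqref{eq:equiv} and the uniform continuity of $F$ on $[-3,3]^{d-1}$, the length of $h_n^{(d)}I_y$ tends to zero.

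Fix $c\in(a,b)$. By strict monotonicity in the first variable, the interiors of the $I_y$ cover the compact interval $I=F(c,[-2,2],0)$. Finitely many of them suffice, so the length of $h_n^{(d)}I$ tends to zero. But $I$ has length at least $\ell$, and its endpoints move by less than $\ell/3$. This proves the claim. The same argument applies to $h^{(2)},\dots,h^{(d-1)}$, so $V$ is equicontinuous on $[-1,1]^{d-1}$.

By the Arzel\`a--Ascoli theorem, any sequence in $V$ has a subsequence $h_n$ such that both $h_n$ and $h_n^{-1}$ converge uniformly on $[-1,1]^{d-1}$. By equicontinuity, $h_n^{-1}h_m$ and $h_nh_m^{-1}$ converge to the identity uniformly on $(-1/2,1/2)^{d-1}$ as $n,m\to\infty$. By Lemma \ref{lem:spread} they converge to the identity in $\cA$. A Polish group is complete in its two-sided uniformity, so $h_n$ converges in $\cA$. Hence $V$ has compact closure.

A subgroup contained in $V$ has relatively compact image in each $\Homeo_+(M_i)$. A compact subgroup of $\Homeo_+(\R)$ is trivial. A non-trivial compact subgroup of $\Homeo_+(\T)$ is conjugate to a group of rotations \cite[Proposition 4.1]{GH}. It therefore has an element with rotation number in $[1/3,2/3]$, and such elements are bounded away from the identity. So a sufficiently small neighbourhood of the identity in $\cA$ contains no non-trivial subgroup, and Theorem \ref{thm:GY} applies.
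\end{proof}

\begin{cor}\label{cor:three}
If $3\leq d<\infty$, then on some component of $M$ an open subgroup of $G$ acts through a subgroup of a conjugate of $\Aff$, $\PSLt$ or $\PSL_k(2,\R)$.
\end{cor}

\begin{proof}
The identity component $\cA^0$ is open in $\cA$, so its preimage in $H$ is open. By Corollary \ref{cor:one}, $\cA^0$ fixes no point of $M_1$. The non-trivial orbits of a connected group on a one-manifold are open, so $\cA^0$ is transitive on $M_1$. Its image is described by Theorem \ref{thm:Lie} and is normalised by the image of $H$. Now apply Lemma \ref{lem:norm}.
\end{proof}

\section{Infinite rank and beyond}

In this section $G$ acts continuously on a finite disjoint union of lines $X=I_1\sqcup\dots\sqcup I_n$, preserving each line and its orientation, and no point has open stabiliser. By Corollary \ref{cor:one}, a closed subset of $I_j$ invariant under an open subgroup is empty or equal to $I_j$.

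\begin{defn}
The line $I_j$ is \emph{rigid} if some open subgroup of $G$ acts on it through a subgroup of a conjugate of $\Aff$ or $\PSLt$. Otherwise it is \emph{flexible}. A \emph{link} is a homeomorphism $I_i\to I_j$, of either orientation, which commutes with some open subgroup of $G$.
\end{defn}

These notions are unchanged on passing to an open subgroup. Links can be composed and inverted. Let $Z_j$ be the group of links from $I_j$ to itself, and let $\cC_j$ be its centraliser in $\Homeo_+(I_j)$. The fixed set of an element of $Z_j$ is invariant under an open subgroup. Hence $Z_j$ acts freely, and in particular preserves orientation.

We use H\"older's theorem in the following form; see \cite[Theorem 6.10]{GH} and \cite[Section 2.2]{NA}. If a non-cyclic subgroup of $\Homeo_+(\R)$ acts freely, then a continuous non-decreasing surjection $\theta\colon\R\to\R$ semi-conjugates it to a dense group of translations, and $\theta$ is unique up to composition with an element of $\Aff$. We count the trivial group as cyclic.

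\begin{lem}\label{lem:cyclic}
If $I_j$ is flexible, then $Z_j$ is cyclic and commutes with $G$. Thus $\cC_j$ is conjugate to $\Homeo_+(\R)$ or to $\Homeo_{\Z}(\R)$.
\end{lem}

\begin{proof}
The group $G$ normalises $Z_j$. Suppose that $Z_j$ is not cyclic, and take $\theta$ as above. By uniqueness, for each $g\in G$ there is $a_g\in\Aff$ with $\theta g=a_g\theta$. The set of points at which $\theta$ is not locally constant is therefore closed, non-empty and $G$--invariant, so it is all of $I_j$. Thus $\theta$ is a homeomorphism conjugating the action into $\Aff$, and $I_j$ is rigid.

So $Z_j$ is cyclic. If it is non-trivial, it has exactly one generator moving points in the positive direction, and conjugation by $G$ fixes that generator.
\end{proof}

For the rest of this section we assume that \emph{every $I_j$ is flexible and there is no link between two different $I_j$}. Then $G$ acts on the one-manifold $M=\bigsqcup_jI_j/Z_j$, and the action on $X$ is a continuous homomorphism
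$$
\phi\colon G\to\cC=\cC_1\times\dots\times\cC_n.
$$
A tuple of points of $X$ is \emph{admissible} if its entries have distinct images in $M$.

\begin{thm}\label{thm:dense}
Every locally invariant set of admissible tuples is open. Every open subgroup of $G$ has dense image in $\cC$.
\end{thm}

\begin{proof}
The projection from admissible $m$--tuples to $P_m(M)$ is an equivariant local homeomorphism. So sufficiently small open pieces of locally invariant sets can be projected or lifted, and remain locally invariant. For the first assertion, it is therefore enough to show that the rank $d$ of the action on $M$ is infinite.

If $d=1$, then a point of $M$ has open stabiliser, and so do its lifts to $X$. This is excluded. If $d=2$, then Theorem \ref{thm:sheet} gives a sheet in $P_2(M)$. A small connected piece of it lifts to a sheet of admissible pairs in $P_2(X)$, and the action on $X$ also has rank two. By Corollary \ref{cor:two}, the lifted sheet lies in the graph of a link. This link belongs to some $Z_j$, contradicting admissibility. If $3\leq d<\infty$, then Corollary \ref{cor:three} makes some $I_j$ rigid, because the lifts of $\PSL_k(2,\R)$ to the line form a conjugate of $\PSLt$. Hence $d=\infty$.

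Let $H$ be an open subgroup and $p$ an admissible tuple. The closure of $Hp$ in the space of admissible tuples is locally invariant, so it is open as well as closed. The groups $\Homeo_+(\R)$ and $\Homeo_{\Z}(\R)$ are convex, so $\cC$ is connected. Therefore $\cC p\subset\overline{Hp}$. Since $H$ and $\cC$ commute with the $Z_j$, it follows that every element of $\cC$ can be approximated by elements of $H$ on any finite subset of $X$. For increasing homeomorphisms this implies approximation on compact sets.
\end{proof}

This is all that is needed for Theorems \ref{thm:circle} and \ref{thm:line}. For Theorem \ref{thm:general} we must also separate the flexible lines from the rigid ones.

\begin{prop}\label{prop:split}
Let $\lambda\colon G\to\Lambda$ be a continuous homomorphism to a Lie group. Let $\widehat G$ be the closure of $(\phi,\lambda)(G)$ in $\cC\times\Lambda$, and let $N=\{l\in\Lambda:(\id,l)\in\widehat G\}$. Then $\lambda^{-1}(N)$ is open in $G$, and $\cC\times N\subset\widehat G$.
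\end{prop}

\begin{proof}
The second assertion follows from the first and Theorem \ref{thm:dense}. The first is trivial if $X$ is empty. Otherwise, we may assume that $\lambda$ has dense image, so that the closed subgroup $N$ is normal. Replacing $\Lambda$ by $\Lambda/N$, we may assume that $N=\{1\}$. We must then show that $\lambda(g)=1$ for small $g$.

For an admissible tuple $p$, let $O_p$ be the closure of $\{(gp,\lambda(g)):g\in G\}$, and put
$$
S_p=\{l\in\Lambda:(p,l)\in O_p\}.
$$
Right multiplication on $\Lambda$ commutes with the action of $G$. So $l\in S_p$ implies $O_pl\subset O_p$, and $S_p$ is a closed semigroup containing $1$.

Take a sequence of admissible tuples, each extending the previous one, whose entries have dense image in $M$. The corresponding sets $S_p$ decrease, and their intersection is $N=\{1\}$. Choose a norm on the Lie algebra of $\Lambda$ such that $\exp$ is injective on the closed unit ball. If $1$ is not isolated in $S_p$, then taking powers shows that $S_p$ meets the compact set $\exp\{\xi:1/2\leq|\xi|\leq1\}$. This cannot happen for all the tuples in our sequence. So we may fix $p$ and a compact neighbourhood $W$ of $1$ with $S_p\cap W=\{1\}$.

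Choose a box $D$ about $p$ whose factors embed disjointly in $M$, so small that $O_p$ misses $D\times\partial W$. Put $O=O_p\cap(D\times W)$, and for $c\in\Lambda$ put
$$
R_c=\{(q,q')\in D\times D:(q,l),(q',lc)\in O\text{ for some }l\}.
$$
The part of $O$ above a compact subset of $D$ is a compact subset of $D\times\Int W$. It follows that $R_c$ is closed in $D\times D$, and that each compact subset of $R_c$ is carried into $R_c$ by small elements of $G$.

Partition $D\times D$ according to the signs, positive, negative or zero, of the differences $q'_i-q_i$. Each part is convex and has $(p,p)$ in its closure. Deleting repeated entries identifies it with an open set of admissible tuples. By Theorem \ref{thm:dense}, $R_c$ meets each part in a relatively open and closed set. So if $R_c$ is non-empty, it contains a whole part, and hence contains $(p,p)$. In that case there is $l$ with $l,lc\in S_p\cap W$, which gives $c=1$.

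For small $g$ we have $(p,gp)\in R_{\lambda(g)}$, and so $\lambda(g)=1$.
\end{proof}

\section{Summary of Results}

A closed subgroup of $\Homeo_+(\R)$ or $\Homeo_+(\T)$ is a Polish group. By separability and Baire's theorem, a point has countable orbit under such a group if and only if its stabiliser is open.

\begin{proof}[Proof of Theorem \ref{thm:line}]
No stabiliser is open, so Section 6 applies with $X=\R$. If the line is flexible, then $G=\cC_1$ by Theorem \ref{thm:dense}, because $G$ is closed. By Lemma \ref{lem:cyclic} we are in case (3) or (4).

If the line is rigid, then an open subgroup of $G$ is conjugate to a closed subgroup of $\Aff$ or $\PSLt$. So $G$ is a Lie group. Its identity component $G^0$ is open, hence has no fixed point, hence is transitive. By Theorem \ref{thm:Lie} and Lemma \ref{lem:norm}, $G$ is conjugate either to $\PSLt$ or to a closed subgroup of $\Aff$ containing the translations. These are cases (2) and (1).
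\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
Let $\widetilde G$ be the group of all lifts to $\R$ of elements of $G$. It is closed and has no countable orbit, and its centre contains the unit translation $T$. The only groups in Theorem \ref{thm:line} with non-trivial centre are the translation group, $\PSLt$ and $\Homeo_{\Z}(\R)$. Conjugate $\widetilde G$ to one of these. Then $T$ becomes a positive translation, which in the last two cases is by an integer $k\geq1$. Passing to the quotient by $T$ conjugates $G$ to $\SO$, $\PSL_k(2,\R)$ or $\Homeo_k(\T)$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\Omega$ be the complement of the closure of the union of the countable orbits. A connected subgroup fixes every point with countable orbit, so it fixes $\T\setminus\Omega$ pointwise. We must show that each point of $\Omega$ is moved by a one-parameter subgroup. If $\Omega=\T$, this follows from Theorem \ref{thm:circle}.

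Otherwise each component of $\Omega$ is a line. Its stabiliser is open in $G$ and acts on it without open point stabilisers. So each component is rigid or flexible. Let $J_1,J_2,\dots$ be the rigid components. Let $I_1,I_2,\dots$ represent the classes of flexible components under the relation of being joined by a link. For every other flexible component, choose a link to it from its representative. These lists may be finite or empty, in which case missing terms are omitted below. Finally, let $x_1,x_2,\dots$ be points with open stabilisers which are dense in $\T\setminus\Omega$.

Choose open subgroups $H_1\supset H_2\supset\cdots$ of $G$ such that:
\begin{enumerate}
\item $H_n$ fixes $x_j$ and preserves $I_j$ and $J_j$, for $j\leq n$;
\item for $j\leq n$, the image of $H_n$ in $\Homeo_+(J_j)$ lies in a fixed conjugate $\Lambda_j$ of $\Aff$ or $\PSLt$;
\item each chosen link commutes with $H_n$ for all large $n$.
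\end{enumerate}
Apply Proposition \ref{prop:split} to the action of $H_n$ on $I_1\sqcup\dots\sqcup I_n$ and the homomorphism $H_n\to\Lambda_1\times\dots\times\Lambda_n$. Let $N_n\subset\Lambda_1\times\dots\times\Lambda_n$ be the resulting closed subgroup. By its definition, $N_{n+1}$ projects into $N_n$.

Suppose that $f\in\Homeo_+(\T)$ is the identity outside $\Omega$, commutes with the chosen links, and satisfies
$$
f|_{I_n}\in\cC_n,\qquad (f|_{J_1},\dots,f|_{J_n})\in N_n\qquad\text{for all }n.
$$
We claim that $f\in G$. Fix a dense sequence in each $I_j$ and each $J_j$. Proposition \ref{prop:split} gives $g_n\in H_n$ which is within $1/n$ of $f$ at the first $n$ points of each of these sequences with $j\leq n$. By (1) and (3), $g_n\to f$ pointwise on a dense subset of the circle, and hence uniformly. Since $G$ is closed, the claim follows.

By Lemma \ref{lem:cyclic}, $\cC_j$ contains a flow without fixed points. Transport it by the chosen links to the other components in the class of $I_j$, and extend it by the identity. By the claim, this gives a one-parameter subgroup of $G$. It moves every point of these components.

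Now let $x\in J_j$, and let $\mathfrak n_n$ be the Lie algebra of $N_n$. For fixed $n$, the images of $\mathfrak n_m$ in $\mathfrak n_n$ decrease with $m$, so they are eventually equal to a subspace $\mathfrak s_n$. The projections $\mathfrak s_{n+1}\to\mathfrak s_n$ are onto. For each $m\geq j$, Proposition \ref{prop:split} shows that the identity component of $N_m$ contains the image of an open subgroup of $G$, so it does not fix $x$. Taking $m$ large, we find $\xi_j\in\mathfrak s_j$ whose flow moves $x$. Extend $\xi_j$ to a sequence $\xi_n\in\mathfrak s_n$ compatible with the projections. The maps $\exp(t\xi_n)$ together define a flow on $\bigcup_nJ_n$, which we extend by the identity. By the claim, this is a one-parameter subgroup of $G$ moving $x$. In both constructions, continuity in $t$ holds at each point of the circle and therefore uniformly.

It remains to prove the equivalences in the theorem. What we have just shown gives $(1)\Rightarrow(2)$. If (2) holds, then for every $\epsilon>0$ there is a finite $\epsilon$--dense set whose pointwise stabiliser is open. This subgroup moves no point by more than $2\epsilon$, which gives (3). The implications $(3)\Rightarrow(4)\Rightarrow(1)$ are immediate.
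\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Let $G$ be the closure of the given group. It has no countable orbit, since an $n$--element set meeting such an orbit could not be mapped to one which misses it. So Theorem \ref{thm:circle} applies. The groups $\SO$ and $\PSL_k(2,\R)$ have dimension at most three, so they are not transitive on the $n$--dimensional manifold of $n$--element sets. For $k\geq2$, the group $\Homeo_k(\T)$ preserves the property of containing two points which differ by the rotation through $2\pi/k$, so it is not transitive on these sets either. Hence $G=\Homeo_+(\T)$.
\end{proof}

\end{document}
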